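\documentclass[aps,pre,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Quenched complexity of mixed spherical spin glasses with external magnetic field, at any level of replica symmetry breaking}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We prove a Parisi formula for the typical number of local minima of a mixed spherical spin glass in a magnetic field. The quenched complexity is the Legendre transform of the zero temperature Crisanti--Sommers functional, minimized with a cap on the order parameter. The formula holds under an explicit stability condition, for any mixture and any pattern of replica symmetry breaking, including cases where the annealed computation fails. For the pure $p$-spin model in a field, it shows that the replica solution of Cavagna, Garrahan and Giardina is exact at zero temperature, from the ground state up to the threshold. We also obtain the complexity of the Thouless--Anderson--Palmer states whose self-overlap lies in a suitable window.
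\end{abstract}

\maketitle

\section{Introduction}

The number of metastable states of a mean-field glass is exponentially large, and it can be averaged in two ways. The logarithm of its mean gives the annealed complexity, which follows from the Kac--Rice formula \cite{ABC,AB,Fyo}. The mean of its logarithm gives the quenched complexity. Only the latter describes a typical sample. The two are expected to differ when the states are correlated, as they are in a magnetic field.

Cavagna, Garrahan and Giardina \cite{CGG} computed the quenched complexity of the spherical $p$-spin model in a field. They used replicas, dropped the modulus of the Hessian determinant, and chose a supersymmetric, replica symmetric saddle point. Their result agrees with Monasson's method \cite{Mon}, and at the lower band edge it reproduces the statics with one step of replica symmetry breaking (RSB). Later work identified the supersymmetric complexity with a Legendre transform of the static free energy at any level of RSB \cite{ACGP}, and developed the replicated Kac--Rice method for spherical models \cite{Ros,KDK}. These calculations are heuristic, and the supersymmetric saddle point is not always the right one \cite{CLPR}. For Ising spins, Boursier \cite{Bou} has stated the Legendre relation as a conjecture and suggested that it is a conditional annealed complexity.

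Rigorous results concern cases where the two averages agree. These are the pure models in zero field \cite{Sub17,SZ}, strong fields that make the landscape trivial \cite{BCNS}, and the ground state energy of 1-RSB models \cite{HS}. The first two moments are also known to match on the exponential scale for nearly pure mixtures \cite{BSZ}, and when only the radial derivative is fixed \cite{BS}. In November 2026, McKenna and Wu \cite{MW} noted that they knew of no spherical spin glass whose quenched complexity had been computed rigorously in a case where it differs from the annealed one.

Here we give such a computation, for general mixtures and fields. The functional we obtain is the supersymmetric one of \cite{CGG,KDK}. What is new is its proof, with no ansatz on the overlaps, and an explicit domain of validity. We count exact local minima.

Several ideas are borrowed. The decomposition into bands and the concentration of many orthogonal replicas are due to Subag \cite{Sub18}. So is the principle, for free energies, that the innermost relevant band is annealed \cite{Sub21}. From Huang and Sellke we take the truncation of a first moment to typical points \cite{HS}, and the resampling of the disorder to compare exact and approximate critical points \cite{HS2}. Ramsey's theorem was used to extract equidistant configurations in \cite{GK}.

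Section~\ref{sec:model} defines the model and states the result. Section~\ref{sec:statics} relates the variational problem to the static one. Section~\ref{sec:band} reduces the count to a single band, and Sections~\ref{sec:upper} and \ref{sec:lower} prove the two bounds. Section~\ref{sec:plane} treats the $p$-spin model and positive temperature. Section~\ref{sec:concl} contains the conclusions.

\section{Model and Complexity}\label{sec:model}

For $x\in\mathbb{R}^N$ let
\beq
H(x)=\frac1{\sqrt N}\sum_{p=1}^P\sqrt{\gamma_p}\sum_{i_1,\dots,i_p}J_{i_1\dots i_p}x_{i_1}\cdots x_{i_p},
\qquad \xi(t)=\sum_{p=1}^P\gamma_pt^p ,
\label{model}
\eeq
where the $J$ are independent standard Gaussians, $P\ge3$, $\gamma_P>0$ and $\gamma_1=h^2$. Then $\EE H(x)H(x')=\xi(x\cdot x')/N$. The spins are $\sqrt N\sigma$ with $|\sigma|=1$ and the energy is $-NH(\sigma)$. The states are therefore the local \emph{maxima} of $H$ on the unit sphere. The model of \cite{CGG} is $\xi(t)=h^2t+t^p/2$, with repeated indices included as usual. We write $K=\xi''(1)$.

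The term $p=1$ is a Gaussian field. Our quenched results also hold for a uniform field $h$. By rotation invariance this changes $H$ by a linear form of norm $o(1)$, which the proofs allow.

Let $\mathcal N(E,\eta)$ be the number of states with $|H-E|\le\eta$. We say that the complexity at $E$ equals $\Sigma$ if $N^{-1}\ln\mathcal N(E,\eta)\to\Sigma$ in probability, as $N\to\infty$ and then $\eta\to0$. B\'ezout's theorem gives $\mathcal N\le C^N$, so $N^{-1}\EE\ln(1+\mathcal N)$ then has the same limit.

A \emph{profile} is a positive, nonincreasing, concave function $\chi$. The zero temperature Parisi formula \cite{ChenSen,JT} states that $\max_{|x|^2=t}H(x)$ converges in probability to
\beq
E_0(t)=\inf_\chi\cQ_t(\chi),\qquad
\cQ_t(\chi)=\frac12\xi'(0)\chi(0)+\frac12\int_0^t\Big(\xi''\chi+\frac1\chi\Big)ds .
\label{parisi}
\eeq
It holds for every mixture. Moreover \cite{ChenSen},
\beq
E_0(t)\le\sqrt{t\xi'(t)},\qquad\text{with equality if } t\xi''(t)\le\xi'(t).
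\label{trivial}
\eeq
For $y>0$ we cap the slope of the profile and define
\beq
\phi(y)=y\min_{\chi'\ge-y}\cQ_1(\chi),\qquad E=\phi'(y),\qquad \Sigma=\phi(y)-yE .
\label{phi}
\eeq
The minimum exists by compactness and is unique by strict convexity. From now on $\chi$ is the minimizer, and
\beq
L=\chi(1),\qquad G(t)=\xi'(t)-\int_0^t\frac{ds}{\chi(s)^2},\qquad g(t)=\int_t^1G(s)\,ds .
\eeq
We call $q$ the largest minimizer of $g$ on $[0,1]$, and put $A=\chi(q)$.

The stability condition is expressed in terms of bands. If $|x|^2=t$ and $\tau\perp x$, the field $H(x+\tau)-H(x)-\nabla H(x)\cdot\tau$ has the form (\ref{model}), with mixture
\beq
\xi_t(s)=\xi(t+s)-\xi(t)-\xi'(t)s .
\eeq
We call it the \emph{band} $t$, and consider it on the sphere $|\tau|^2=\rho$. Its parameters are
\beq
\rho=1-t,\qquad v=\xi_t(\rho),\qquad a=\xi_t'(\rho),\qquad b=a/\rho,\qquad c=\xi''(t).
\eeq
A band has no linear term, $\xi_t''(\rho)=K$, and $(\xi_t)_s=\xi_{t+s}$.

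Let $\Omega(R)$ be the average of $\ln|R-\lambda|$ over the semicircle law of variance $K$. It is a $C^1$ function. For $R=1/l+Kl$ with $Kl^2\le1$, one has $\Omega=Kl^2/2-\ln l$ and $\Omega'=l$. Define
\beq
\psi(t,R)=\frac12-\frac12\ln b+\Omega(R)+\frac{y^2v}2-\frac{(R-ya)^2}{2(b+K)},\qquad
\psi(t)=\max_{R\ge2\sqrt K}\psi(t,R),
\label{psi}
\eeq
and $U(t)=yE_0(t)+\psi(t)$. The function $\psi(t,R)$ is strictly concave on $R\ge2\sqrt K$. Both $\psi$ and $U$ are continuous on $[0,1]$, with $\psi(1)=0$.

Let $L_t$ be the positive root of $bL_t(L_t+y\rho)=1$. We call the band $t<1$ \emph{stable} if $KL_t^2<1$. In that case the maximum in (\ref{psi}) is at $R=1/L_t+KL_t$, and
\beq
\psi(t)=B_t(L_t)=\min_{l>0}B_t(l),\qquad
B_t(l)=\frac12\Big[y^2v+yla+\ln\Big(1+\frac{y\rho}l\Big)\Big].
\label{B}
\eeq
Otherwise the maximum is at $R=2\sqrt K$. We say that $y$ is \emph{regular} if
\begin{enumerate}
\item[(a)] every band $t\in[q,1)$ is stable, and
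\item[(b)] $U(t)\le\phi(y)$ for every unstable band $t$.
\end{enumerate}

\medskip\noindent\textbf{Main result.} \emph{If $y$ is regular, then in probability}
\beq
\lim_{N\to\infty}\frac1N\ln\sum_{\text{states }\sigma}e^{yNH(\sigma)}=\phi(y),
\label{main}
\eeq
\emph{and the complexity at $E=\phi'(y)$ equals $\Sigma=\phi(y)-yE$.}\medskip

For every mixture and field, all bands are stable, and hence $y$ is regular, as soon as
\beq
y>\xi'''(1)/\xi''(1)^{3/2}.
\label{suff}
\eeq
To see this, put $n=\xi'''(1)/K$. Jensen's inequality gives $\xi''(s)\ge Ks^n$. Since $t^n(1+n\rho)\le1$,
\beq
\frac bK\ge\frac{1-t^{n+1}}{(n+1)\rho}\ge\frac1{1+n\rho},
\label{jensen}
\eeq
while stability means $K/b<1+y\sqrt K\rho$. For the $p$-spin model we show in Section~\ref{sec:plane} that, when $\Sigma>0$, the single condition $KL^2<1$ is enough.

We shall use four standard facts. Below, w.h.p.\ means with probability tending to one, and $o_\eps(1)$ is an error that vanishes as $\eps\to0$ after $N\to\infty$.

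(i) For every $M$ there is $C$ such that, with probability at least $1-e^{-MN}$, all the tensors $J/\sqrt N$ have norm at most $C$ as multilinear forms. We then call the field \emph{tame}. All its derivatives are bounded on bounded sets, uniformly in $N$. In particular, the convergence to $E_0(t)$ is uniform in $t$.

(ii) W.h.p., for all $|x|\le1$ at once, the spectral distribution of $\nabla^2H(x)$ is within $o(1)$ of the semicircle law of variance $\xi''(|x|^2)$. Indeed, on $x^\perp$ this matrix belongs to the Gaussian orthogonal ensemble (GOE). Deviations have probability $e^{-cN^2}$ \cite{BG}, and one concludes with a net and (i).

(iii) If $u$ is obtained from (\ref{model}) by replacing $J$ with $\sqrt N\,\mathsf T$, let $\|u\|$ be the Euclidean norm of the array $\mathsf T$. Let $\cE^r$ be the $r$-neighborhood of an event $\cE$ in this norm, and $\Phi$ the normal distribution function. The Gaussian isoperimetric inequality \cite{Borell} reads
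\beq
\PP(\cE)\ge\Phi(-\alpha\sqrt N)\ \Longrightarrow\ \PP(\cE^r)\ge\Phi\big((r-\alpha)\sqrt N\big).
\label{iso}
\eeq
It holds for any Gaussian law of $J$ with covariance at most the identity. Under such laws, Lipschitz functions of the field concentrate at an exponential rate. The maximum over a sphere is one such function.

(iv) Let $u$ have no linear term, and let $u_3$ be its part of degree at least three. If $\sigma^1,\dots,\sigma^k$ lie in the unit ball and their Gram matrix has norm at most $\Gamma$, then
\beq
\sum_i\big(|u(\sigma^i)|^2+|\nabla u(\sigma^i)|^2+\|\nabla^2u_3(\sigma^i)\|^2\big)\le C\,\Gamma\|u\|^2 .
\label{bessel}
\eeq
This is Bessel's inequality for the tensors $(\sigma^i)^{\otimes m}$, $m\ge1$. Their Gram matrices are Hadamard powers, and so also have norm at most $\Gamma$.

\section{Connection with the statics}\label{sec:statics}

A capped profile can be written as $\chi(t)=L+y\int_t^1\mu([0,s])ds$, with $\mu$ a probability measure on $[0,1]$. Integration by parts gives
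\beq
2\,\delta\cQ_1=G(1)\,\delta L+\int g\,d\,\delta(y\mu).
\label{var}
\eeq
By convexity, $\chi$ is the minimizer if and only if $G(1)=0$ and $\mu$ is carried by the minimizers of $g$. The envelope theorem then shows that $\phi$ is differentiable, with
\beq
\Sigma=-\tfrac12y^2g(q)\ge0 .
\eeq
Without the cap, the mass of $y\mu$ is free, and one has the extra condition $\min g=0$. Thus $\Sigma=0$ exactly when $\chi$ is the static order parameter. This extends to any level of RSB the correspondence found in \cite{CGG} at the lower band edge. In that case $q=1$, $\phi=yE_0(1)$ and $E=E_0(1)$.

For a band $t$, put $A_t=L_t+y\rho$ and
\beq
\Delta_t(s)=y^2\xi_t(s)+\ln\Big(1-\frac{ys}{A_t}\Big)+\frac{ys}{A_t},\qquad0\le s\le\rho .
\eeq
Note that $\Delta_t'(\rho)=0$. We call the band \emph{admissible} if $\Delta_t\le0$. By (\ref{var}), this says that the straight profile $A_t-ys$ solves the capped problem of the band. Its value is $B_t(L_t)$.

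Suppose that $\Sigma>0$. Then $q<1$, and $\chi$ has slope $-y$ on $[q,1]$. Since $q$ minimizes $g$, we have $G(q)=0$ and $G'(q)\le0$. This also holds if $q=0$, because $G(0)=h^2\ge0$. From $G(q)=G(1)=0$ we get $L=L_q$, $A=A_q$ and $\Delta_q(s)=y^2[g(q)-g(q+s)]$. Hence
\beq
\xi''(q)A^2\le1,\qquad \Delta_q<0\ \text{ on }(0,1-q],\qquad\Delta_q(1-q)=-2\Sigma .
\label{atq}
\eeq
On $[0,q]$, the profile $\chi$ satisfies the optimality conditions without the cap. Therefore
\beq
E_0(q)=\cQ_q(\chi),\qquad\phi=yE_0(q)+B_q(L),\qquad E=E_0(q)+yv+La ,
\label{split}
\eeq
with $v$ and $a$ taken at $t=q$.

Let $U^*(s)$ be the supremum of $U(t)$ over those $t\in[s,1]$ that are admissible, unstable, or equal to $1$. We claim that for regular $y$,
\beq
U^*(0)\le\phi,\qquad U^*(s)<\phi\quad\text{for }q<s\le1 .
\label{Ustar}
\eeq
Unstable bands lie below $q$ and are covered by (b). For the other values of $t$, split the integral in $\cQ_1(\chi)$ at $t$. The first part is at least $E_0(t)$, and by admissibility the second is at least $\psi(t)/y$. So $U(t)\le\phi$. Equality requires $\chi$ to minimize $\cQ_t$ without the cap, and hence $g\ge g(t)$ on $[0,t]$. This fails for $t>q$. The values of $t$ that enter $U^*(s)$ for $s>q$ form a compact set, and (\ref{Ustar}) follows.

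\section{Reduction to a single band}\label{sec:band}

We first study a smoothed count. Let $X$ be the field of a band $t$, or else $H$ itself, in which case we set $t=0$ and $\rho=1$. For $\eps>0$ define a measure on the sphere $|\sigma|^2=\rho$ by
\beq
w(d\sigma)=\Big(\frac N{2\pi\eps^2}\Big)^{N/2}
\exp N\Big[yX(\sigma)+\Omega(R)-\frac{|\Pi(\nabla X(\sigma)-R\sigma)|^2}{2\eps^2}\Big]d\sigma .
\label{w}
\eeq
Here $d\sigma$ is the surface measure, and $\Pi$ is the identity or the projector orthogonal to one unit vector $e$. The parameter $R$ ranges over $I=[2\sqrt K-\sqrt\eps,R_{\max}]$, where $R_{\max}$ is a large constant. We write $Z$ for the total mass when $\Pi$ is the identity.

Consider a band. The tangential components of $\nabla X(\sigma)$ have variance $a/N$. They are independent of $X(\sigma)$ and $\sigma\cdot\nabla X/\rho$, which have variances $v/N$ and $(b+K)/N$ and covariance $a/N$. A Gaussian integral gives
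\beq
N^{-1}\ln\EE Z\to\psi_\eps(t,R),
\eeq
where $\psi_\eps$ is (\ref{psi}) with $b$ replaced by $b+\eps^2/\rho$. Uniformly in $t<1$ and $R\in I$,
\beq
\psi_\eps(t,R)\le\psi(t)+o_\eps(1).
\label{psieps}
\eeq
Only the limit $t\to1$ needs checking. There $a,v\to0$ and $b\to K$. For $a=v=0$ and any $b\ge K$, the maximum in (\ref{psi}) is attained at $l=b^{-1/2}$ and equals zero.

On tame fields $N^{-1}\ln Z$ is Lipschitz, so it concentrates around its median. Rescale all bands to the unit sphere and build them from the same couplings. This shows that the medians are equicontinuous on compact sets of $(t,R)\in[0,1)\times\mathbb R$. We restrict $\eps$ to a sequence tending to zero, and $N$ to a subsequence along which the medians converge, to a function $z(t,R)$ for each $\eps$. Nothing is lost, since the final statements do not depend on the subsequence. Markov's inequality gives $z\le\psi_\eps$, so $z\to-\infty$ as $t\to1$.

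Lowering the dimension by a bounded amount cannot increase this exponent. Indeed, on a subsphere the missing components of the gradient are independent of the restricted field and have variance $O(1/N)$. W.h.p.\ they are $o(1)$ on most of its weight. Thickening the subsphere by $1/N$ then costs only a factor $e^{-o(N)}$.

The following statement holds for $X$ in dimension $N$ or $N-1$.

\medskip\noindent\textbf{Reduction.} \emph{Fix $\eps,\eta,M>0$. If $k$ and then $N$ are large, the following holds with probability at least $1-e^{-MN}$. For all $R\in I$, all $\Pi$ and every set $S$ with $w(S)>0$, there are $\sigma^1,\dots,\sigma^k\in S$ whose barycenter $x$ satisfies $\sigma^i\cdot\sigma^j=|x|^2+O(1/k)$ for $i\ne j$, and}
\beq
N^{-1}\ln w(S)\le yX(x)+\max\{z(t+|x|^2,R),-1/\eta\}+\eta .
\label{red}
\eeq

To prove this, take $X$ tame. Constants may depend on $\eps,\eta,M$, but not on $k$. Divide $[-1,1]$ into intervals of length $1/k$. By Ramsey's theorem, any long enough list of points contains $k$ points whose mutual overlaps all lie in one interval. Apply this to independent samples from $w$ on $S$. It shows that such $k$-tuples carry a fraction of $w(S)^k$ that is bounded below in terms of $k$ alone. Their overlaps equal $|x|^2+O(1/k)$.

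Losing a further factor $e^{CN\ln k}$, we may assume that their barycenters lie within $1/k$ of one point $x'$ of a fixed net. The vectors $\sigma^i-x'$ then have mutual products $O(1/k)$, so their Gram matrix has bounded norm.

If $\rho-|x'|^2\le t_0$, the $\sigma^i$ lie within $\sqrt{2t_0}$ of $x'$. A volume bound then gives $N^{-1}\ln w(S)\le C+\frac12\ln t_0$. This proves (\ref{red}) once $t_0$ is fixed small enough.

Otherwise, let $W$ be spanned by $x'$ and by net points within $1/k$ of $e$ and of $\nabla X(x')$. There are at most $e^{CN\ln k}$ possible pairs $(x',W)$. For each fixed pair,
\[
X'(\tau)=X(x'+\tau)-X(x')-\nabla X(x')\cdot\tau,\qquad\tau\in W^\perp,
\]
is the field of the band $t+|x'|^2$.

Let $\tau^i$ be the projection of $\sigma^i$ on $W^\perp$, rescaled to squared length $\rho-|x'|^2$. Since $\dim W\le3$, the Gram bound gives $\sum_i|\sigma^i-x'-\tau^i|^2\le C$. In particular, the $\tau^i$ have a bounded Gram matrix too. In (\ref{w}) we drop the components of the gradient along $W$ and replace $\sigma^i$ by $x'+\tau^i$. The total error in the exponent, including that of the surface element, is at most $CN\sqrt k$. Thus
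\beq
w(S)^k\le e^{CN\sqrt k}\,e^{kNyX(x')}\int\prod_iw_{X'}(d\tau^i),
\label{tuple}
\eeq
where the integral runs over tuples with bounded Gram matrix.

With probability at least $1/2$, a band field is tame and has $N^{-1}\ln Z\le z+\eta/2$ for all $R\in I$. Apply (\ref{iso}) and a union bound over $(x',W)$. Outside an event of probability $e^{-2MN}$, every $X'$ equals such a field plus some $u$ with $\|u\|\le C\sqrt{\ln k}$. By (\ref{bessel}), removing $u$ changes the exponent in (\ref{tuple}) by at most $CN\sqrt{k\ln k}$. The remaining integral is at most $e^{kN(z+\eta/2)}$. Taking the $k$-th root proves (\ref{red}).

We also need the law $\PP_\sigma$ of a band field tilted by the density of $w$ at a fixed point $\sigma$, with $\Pi$ the identity. It is Gaussian with covariance at most the identity. For rotation invariant events,
\beq
\PP_\sigma(\cE)=\EE[Z\,1_\cE]/\EE Z .
\label{tilt}
\eeq
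Since $\EE Z^2\le e^{CN}$, the event on which the Reduction fails contributes negligibly to $\EE Z$ when $M$ is large.

Let the band be stable, take $R=1/L_t+KL_t$, and write $\nu=\xi_t$. The factor $e^{yNX(\sigma)}$ shifts the mean of $X(x)$ by $y\nu(x\cdot\sigma)$. The other factor pins $\nabla X(\sigma)$ to $R\sigma$, up to $O(\eps)$. We regress on this gradient and use $(R-ya)/(b+K)=L_t$. Under $\PP_\sigma$, w.h.p.\ and uniformly on the ball,
\beq
X(x)=y\nu(x\cdot\sigma)+\frac{L_t}\rho(x\cdot\sigma)\nu'(x\cdot\sigma)+X^\circ(x)+O(\eps),
\label{planted}
\eeq
where $X^\circ$ is centered, with covariance $N^{-1}[\nu(x\cdot x')-\nu'(x\cdot\sigma)\nu'(x'\cdot\sigma)\,x_\perp\cdot x'_\perp/a]$. Here $x_\perp$ is the component of $x$ orthogonal to $\sigma$.

The set $x\cdot\sigma=|x|^2=s$ is a sphere of squared radius $s(1-s/\rho)$. On it, $X^\circ$ is again a mixed model, up to a constant of order $N^{-1/2}$. By (\ref{trivial}), the maximum of $X$ on this set is at most $T_t(s)+o_\eps(1)$, where
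\beq
T_t(s)=y\nu(s)+\frac{L_ts}\rho\nu'(s)+\sqrt{\alpha_1\alpha_2},\qquad
\alpha_1=\frac s{A_t}\Big(1-\frac{\nu'(s)}a\Big),\quad\alpha_2=A_t\nu'(s)\Big(1-\frac s\rho\Big).
\label{T}
\eeq
The bound is attained if
\beq
s(1-s/\rho)\,\nu''(s)\le\nu'(s)\big(1-\nu'(s)/a\big).
\label{attained}
\eeq
The relation $aL_tA_t=\rho$ gives $\alpha_1+\alpha_2=s/A_t+\nu'(s)[L_t-2L_ts/\rho+y(\rho-s)]$. The band $t+s$ has $a-\nu'(s)$ in place of $a$, and $v-\nu(s)-(\rho-s)\nu'(s)$ in place of $v$. Substituting in (\ref{B}), we obtain the identity
\beq
yT_t(s)+B_{t+s}(L_t)=B_t(L_t)+\tfrac12\Delta_t(s)-\tfrac y2\big(\sqrt{\alpha_1}-\sqrt{\alpha_2}\big)^2 .
\label{square}
\eeq

\section{Upper bound on the complexity}\label{sec:upper}

Fix $s\in[0,1)$. We show that for $X=H$, w.h.p.\ and for all $R$, $\Pi$ and unit vectors $e$,
\beq
N^{-1}\ln w(\{\sigma\cdot e\ge\sqrt s\})\le U^*(s)+o_\eps(1).
\label{soft}
\eeq
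A barycenter of points of this cap has $|x|^2\ge s$. By (\ref{red}) and (\ref{parisi}), it suffices to bound the maximum of $yE_0(t)+z(t,R)$ over $[s,1)\times I$. Among the maximizers, let $(t,R)$ be one with the largest $t$.

The first step is to show that this band is annealed:
\beq
z(t,R)=\psi_\eps(t,R).
\label{annealed}
\eeq
Let $E_0^t$ be the function (\ref{parisi}) for the mixture $\xi_t$. Splitting the integral gives $E_0(t)+E_0^t(t')\le E_0(t+t')$. Our choice of $t$ therefore implies
\beq
yE_0^t(t')+z(t+t',R)<z(t,R)\qquad\text{for all }t'>0 .
\label{strict}
\eeq
Let $\cE$ be the event that $N^{-1}\ln Z\ge z-o(1)$ and that $X(x)\le E_0^t(|x|^2)+o(1)$ for all $x$. It is rotation invariant and holds w.h.p.

Suppose that $\Lambda=\psi_\eps-z>0$. By (\ref{tilt}), $\PP_\sigma(\cE)\ge e^{-N\Lambda-o(N)}$. For small $r$, the inequality (\ref{iso}) under $\PP_\sigma$ gives
\beq
N^{-1}\ln\EE[Z\,1_{\cE^r}]\ge z+r\sqrt{2\Lambda}-r^2/2-o(1).
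\label{gain}
\eeq
A band has no linear term, so on $\cE^r$ we have $X(x)\le E_0^t(|x|^2)+Cr|x|^2+o(1)$. By the Reduction, the left side of (\ref{gain}) is asymptotically at most
\[
\max_{t'\ge0}\big[yE_0^t(t')+z(t+t',R)+Cyrt'\big].
\]
By (\ref{strict}), the maximizing $t'$ tends to zero with $r$. The last expression is therefore $z+o(r)$. This contradicts (\ref{gain}) and proves (\ref{annealed}).

The function $z-\Omega+\rho R^2/2\eps^2$ is convex in $R$, and $\psi_\eps$ touches $z$ from above. Hence $z$ is differentiable in $R$ at the maximizer, with $\partial_Rz=\partial_R\psi_\eps$. So $R$ satisfies the first order conditions for a maximum of $\psi_\eps(t,\cdot)$ on $I$.

Now let $\eps\to0$, and let $(t,R)$ denote any limit point of the maximizers. By (\ref{psieps}), the limiting value is at most $U(t)$. If $t=1$ or the band $t$ is unstable, we are done. Otherwise, the first order conditions and concavity give $R=1/L_t+KL_t$. It remains to show that the band is admissible.

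Suppose that $\Delta_t$ has a positive maximum at $s'\in(0,\rho]$, and put $A'=A_t-ys'$. Then $\Delta_t'(s')=0$, and $\Delta_t''(s')\le0$ if $s'<\rho$. These conditions read
\[
\nu'(s')=\frac{s'}{A_tA'},\qquad\nu''(s')\le\frac1{A'^2}.
\]
The first gives $\alpha_1=\alpha_2=s'(\rho-s')/(\rho A')$, and so $T_t(s')=y\nu(s')+A'\nu'(s')$. The second is then exactly (\ref{attained}), which is trivial for $s'=\rho$. On the other hand, the straight profile going from $A_t$ to $A'$ gives
\[
yE_0^t(s')\le\tfrac12\big[y^2\nu(s')+yA'\nu'(s')+\ln(A_t/A')\big]=yT_t(s')-\tfrac12\Delta_t(s').
\]
Thus for small $\eps$, under $\PP_\sigma$, the maximum of $X$ on $|x|^2=s'$ exceeds $E_0^t(s')$ by a fixed amount. By concentration, $\PP_\sigma(\cE)$ is exponentially small. But (\ref{tilt}) and (\ref{annealed}) give $\PP_\sigma(\cE)\ge e^{-o(N)}$. This contradiction proves (\ref{soft}).

Next we pass from $w$ to the states. Write the interaction part of $H$ as $\sqrt{1-\theta^2}$ times one copy plus $\theta$ times an independent copy. Let $H'$ be the first copy plus the Gaussian field, so that $H'$ has the law (\ref{model}). Given a tame $H'$, the spherical gradient $\nabla_{\rm sp}H(\sigma)$ is Gaussian. Its mean is $\nabla_{\rm sp}H'(\sigma)+O(\theta^2)$, and each component has variance $\theta^2(\xi'(1)-h^2)/N$. Its density at zero is at most
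\[
e^{O(\theta)N}\Big(\frac N{2\pi\eps^2}\Big)^{N/2}e^{-N|\nabla_{\rm sp}H'(\sigma)|^2/2\eps^2},\qquad
\eps^2=\frac{\theta^2(\xi'(1)-h^2)}{1-\theta}.
\]
On the events (i) and (ii), every state has $\sigma\cdot\nabla H\ge2\sqrt K-o(1)$. Hence $R=\sigma\cdot\nabla H'$ lies in $I$, and the modulus of the Hessian determinant is at most $e^{N[\Omega(R)+o_\eps(1)]}$.

Apply the Kac--Rice formula \cite{AT} conditionally on $H'$, and round $R$ to a grid of mesh $1/N$. On these events, the conditional mean of the sum in (\ref{main}) is at most $e^{No_\eps(1)}\sup_{R\in I}Z_{H'}$. Markov's inequality, (\ref{soft}) for two hemispheres, and (\ref{Ustar}) give, w.h.p.,
\beq
N^{-1}\ln\sum_{\text{states}}e^{yNH(\sigma)}\le\phi+o(1).
\label{upper}
\eeq
In particular $N^{-1}\ln\mathcal N(E,\eta)\le\Sigma+y\eta+o(1)$.

The lower bound will require a variant for slices of the sphere. Fix $\delta>0$ and $s\in[0,1)$. W.h.p., for every $e$ and every $\delta$-separated family of points with $\sigma^i\cdot e\ge\sqrt s+\delta$ and $\Pi(\nabla H(\sigma^i)-R_i\sigma^i)=0$, where $2\sqrt K\le R_i\le R_{\max}$,
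\beq
N^{-1}\ln\sum_ie^{yNH(\sigma^i)}\le U^*(s)+o(1).
\label{slice}
\eeq
Without the condition on $\sigma^i\cdot e$, the same holds with $U^*(0)$.

To prove this, put $\sD=\nabla^2H(\sigma^i)-R_i$. Consider tangent displacements $\bv$ with $\bv\cdot(\sD^2+\sqrt\eps)\bv\le4\eps^2$. They have $|\bv|\le2\eps^{3/4}$. By Taylor's formula, the penalty in (\ref{w}) at the displaced point is at most $\bv\cdot(\sD^2+\sqrt\eps)\bv/2\eps^2+o_\eps(1)$. These displacements carry at least half of the corresponding Gaussian integral. By (ii), its determinant cancels $e^{N\Omega(R_i)}$ up to a factor $e^{No_\eps(1)}$. So each point has a neighborhood of weight at least $e^{N[yH(\sigma^i)-o_\eps(1)]}$. For small $\eps$ the neighborhoods are disjoint. Rounding the $R_i$ and using (\ref{soft}) gives (\ref{slice}).

\section{Lower bound on the complexity}\label{sec:lower}

If $\Sigma=0$, the global maximum provides the lower bound. We therefore assume $\Sigma>0$. We first find many maxima of $H$ on a slice of the sphere, and then turn them into states.

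Let $X$ be the field of the band $q$ in dimension $N-1$, let $R=1/L+KL$, and let $\Pi$ be the identity. Call a point $\tau$ \emph{typical} if
\[
|X(\tau)-yv-La|+|\nabla X(\tau)-R\tau|\le o_\eps(1),
\]
and if $X(x)\le T_q(|x|^2)+o_\eps(1)$ for all $x$ in the ball with $|(\tau-x)\cdot x|\le\eps$. By (\ref{planted}) and (\ref{T}), the tolerances can be chosen so that $\tau$ is typical w.h.p.\ under $\PP_\tau$.

The barycenter in the Reduction satisfies $(\sigma^1-x)\cdot x=O(1/k)$. By (a), (\ref{B}) and (\ref{psieps}), we have $z(q+s,R)\le B_{q+s}(L)+o_\eps(1)$. So (\ref{red}) and (\ref{square}) give, for every set $S$ of typical points,
\beq
N^{-1}\ln w(S)\le B_q(L)+\tfrac12\Delta_q(|x|^2)+o_\eps(1),
\label{spread}
\eeq
where $x$ is the barycenter supplied by the Reduction.

Let $Z_1$ be the weight of the typical points, set to zero if the Reduction fails. Recall that $\Delta_q\le0$ and $N^{-1}\ln\EE Z=B_q(L)+o_\eps(1)$. Then
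\beq
\EE Z_1\ge\tfrac34\,\EE Z,\qquad Z_1\le e^N\,\EE Z .
\label{trunc}
\eeq

We also need to control the Hessian. Choose $L'$ with $L<L'<\min(A,K^{-1/2})$, and put
\[
\omega=1/L'+cL',\qquad4\kappa=R-1/L'-KL'>0,\qquad c=\xi''(q).
\]
By (\ref{atq}), $\omega>1/A+cA$. The Stieltjes transform at $\omega$ of the semicircle law of variance $c$ equals $L'$. Call a symmetric matrix $\sD$ \emph{acceptable} if $\sD<\omega$ and $N^{-1}\mathrm{tr}(\omega-\sD)^{-1}\le L'+\kappa/K$.

Split $X=X_2+X_3$ into its quadratic part and the rest. On $\tau^\perp$, the matrix $\nabla^2X_3(\tau)$ is a GOE matrix of variance $K-c$. It is independent of $X_2$, $X_3(\tau)$ and $\nabla X_3(\tau)$. For a fixed acceptable $\sD$, the Sudakov--Fernique inequality \cite{AT} bounds the mean top eigenvalue of $\sD+\nabla^2X_3(\tau)$ on $\tau^\perp$ by
\[
\EE\max_{|\bv|=1}\Big[\bv\cdot\sD\bv+2\sqrt{\tfrac{K-c}N}\,\mathbf g\cdot\bv\Big]
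\le\omega+\frac{K-c}N\,\mathrm{tr}(\omega-\sD)^{-1}\le R-3\kappa ,
\]
where $\mathbf g$ is a standard Gaussian vector. By concentration, w.h.p.
\beq
\sD+\nabla^2X_3(\tau)\le R-2\kappa\quad\text{on }\tau^\perp .
\label{gap}
\eeq
Let $Z_\sD$ be the part of $Z_1$ carried by points that satisfy (\ref{gap}). Then $\EE[Z_1-Z_\sD|X_2]\le\frac14\EE[Z|X_2]$.

Let $\mathcal S$ be the set of $X_2$ for which $\EE[Z_1|X_2]\ge\frac14\EE Z+\frac14\EE[Z|X_2]$. By (\ref{trunc}), $\PP(\mathcal S)\ge e^{-N}/4$. For $X_2\in\mathcal S$ and any acceptable $\sD$ we have $\EE[Z_\sD|X_2]\ge\frac14\EE Z$. Using (\ref{trunc}) again,
\[
\PP\big(Z_\sD\ge\EE Z/8\,\big|\,X_2\big)\ge e^{-N}/8 .
\]
Now apply (\ref{iso}) twice: first to $X_2$ and the set $\mathcal S$, then to $X_3$ given $X_2$. For every $M$ this yields an $r$, \emph{independent of $\eps$}, with the following property. Outside an event of probability $e^{-MN}$, if $\sD=\nabla^2X_2$ is acceptable, then $X=\tilde X+u$ with $\|u\|\le r$ and $Z_\sD(\tilde X)\ge\EE Z/8$.

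The perturbation $u$ is not small, but it affects few points. Fix $\eta>0$. Let $S$ be the set of typical points of $\tilde X$ at which $|u|+|\nabla u|+\|\nabla^2u_3\|>\eta$. A tuple supplied by the Reduction has Gram norm at most $C+k|x|^2$. For large $k$, (\ref{bessel}) therefore forces $|x|^2\ge\eta^2/Cr^2$. By (\ref{atq}) and (\ref{spread}), $w(S)$ is exponentially smaller than $\EE Z$ once $\eps$ is small. We discard $S$.

If instead $S$ is a set of typical points in a ball of radius $\delta$, then $|x|^2\ge\rho-C\delta$. Since $\Delta_q(\rho)=-2\Sigma$, the weight of $S$ is at most $e^{-N[\Sigma-o_\delta(1)-o_\eps(1)]}\,\EE Z$. So, for small $\eps$, the remaining points contain a $\delta$-separated family of size $e^{N[\Sigma-o_\delta(1)]}$. At each of its points,
\beq
X=yv+La+O(\eta),\qquad\nabla X=R\tau+O(\eta),\qquad\nabla^2X\le R-2\kappa+\eta\ \text{ on }\tau^\perp .
\label{approx}
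\eeq

We now place this band in the original model. If $q=0$, then $h=0$. We take $x=0$ and any fixed equator, and $\sD$ is acceptable w.h.p.\ because $2\sqrt c<\omega$.

If $q>0$, choose $M$ so large that the above holds for the bands at all points of an $\eta$-net of $|x|^2=q$. Let $x_*$ maximize $H$ on that sphere. The function $\lambda\mapsto H(\lambda x_*)-\cQ_{\lambda^2q}(\chi)$ is at most $o(1)$, and by (\ref{split}) it is $o(1)$ at $\lambda=1$. Its second derivative is bounded, so its first derivative at $\lambda=1$ is $o(1)$. The Lagrange multiplier of $x_*$ is therefore $1/A+cA+o(1)$, and this number bounds $\nabla^2H(x_*)$ on $x_*^\perp$.

Let $x$ be the nearest net point. For small $\eta$, the last bound and (ii) show that $\nabla^2H(x)$ on $x^\perp$ is acceptable. Also $H(x+\tau)=E_0(q)+X(\tau)+O(\eta)$ for $\tau\perp x$, and the error is affine in $\tau$.

If $\eta\ll\delta$, Newton's method turns the points (\ref{approx}) into distinct exact maxima on the slice. Renaming the errors, we have proved the following. \emph{For every $\eta>0$, w.h.p.\ there is a slice $\sigma\cdot e=\sqrt q$ on which $H$ has at least $e^{N(\Sigma-\eta)}$ local maxima $\sigma^i$, with Hessian at most $-\kappa$, value within $\eta$ of $E$, and multiplier within $\eta$ of $R$.} Since $\kappa$ does not depend on $\eta$, these maxima are separated by a distance that does not depend on $\eta$ either.

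It remains to treat the direction across the slice. Let $\hat\tau$ be the unit vector along $\sigma^i-\sqrt q\,e$. Near $\sigma^i$ we use the coordinates
\[
\sigma=(\sqrt q+s)\,e+\sqrt{1-(\sqrt q+s)^2}\,\big(\bv+\sqrt{1-\bv\cdot\bv}\,\hat\tau\big),\qquad\bv\perp e,\hat\tau .
\]
A tame $H$ is holomorphic and bounded for complex $(s,\bv)$ in a ball of fixed radius. By the implicit function theorem, the maximum continues to a critical point $\bv_i(s)$ on each nearby slice. Its height $H_i(s)$ is holomorphic and bounded on a disc $|s|<2s_0$. Neither the radius nor the bound depends on $N$, $i$ or $\eta$. We take $s_0$ so small that, for real $s$, these points remain separated and nondegenerate maxima of their slices, with multiplier above $2\sqrt K$.

Apply (\ref{slice}) and (\ref{Ustar}) on a grid of values of $s$ of mesh $\eta$, and recall that $\phi=\Sigma+yE$. For small $\eta$, all but an exponentially small fraction of the indices $i$ satisfy
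\beq
H_i(s)\le E+C\eta\quad\text{for }-s_0\le s\le s_0,\qquad H_i(s_0)\le E-c_0 .
\label{ridge}
\eeq
Here $c_0>0$ comes from the strict inequality in (\ref{Ustar}), and does not depend on $\eta$.

Consider the holomorphic functions on the disc that obey our bound and whose values at $0$ and $s_0$ differ by at least $c_0/2$. By Montel's theorem they form a compact family, and none of them is constant on an interval. So for each small $\delta>0$, their oscillations on $[0,\delta]$ and on $[-\delta,0]$ are bounded below. Since $H_i(0)\ge E-\eta$, the first bound in (\ref{ridge}) shows that for small $\eta$ these oscillations are downward. There are thus $s_-\in[-\delta,0)$ and $s_+\in(0,\delta]$ with $H_i(s_\pm)\le E-c_1(\delta)$.

We call the set $s_-\le s\le s_+$, $|\bv-\bv_i(s)|\le\delta$ a \emph{trap}. On its two ends $H\le E-c_1$, and on its side $H\le E+C\eta-\kappa\delta^2/C$. For small $\eta$, then, $H\le E-c_2(\delta)$ on the whole boundary, while $H(\sigma^i)\ge E-\eta$. Each trap contains a state with $|H-E|\le C\eta$, and for small $\delta$ the traps are disjoint. This gives at least $\frac12e^{N(\Sigma-\eta)}$ states. Together with (\ref{upper}), it proves the main result.

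\section{Behavior of the Complexity with Field and Temperature}\label{sec:plane}

We begin at zero temperature and assume that $1/\sqrt{\xi''}$ is convex on $(0,1]$. This includes the pure $p$-spin model in any field. The saddle point equations of \cite{CGG} become
\beq
\xi'(q)=\frac q{A^2},\qquad\xi'(1)-\xi'(q)=\frac{1-q}{LA},\qquad A=L+y(1-q),
\label{cgg}
\eeq
and their solution gives
\beq
E=\frac1A+y\,\xi_q(1-q),\qquad
\Sigma=\frac12\Big[\ln\frac AL-\frac{y(1-q)}A-y^2\xi_q(1-q)\Big].
\label{cggsol}
\eeq
We show that \emph{every solution of (\ref{cgg}) with $0\le q<1$, $L,y>0$, $\Sigma>0$ and $KL^2<1$ gives the exact quenched complexity.} The edges of this range are the ground state, $\Sigma=0$, and the threshold, $KL^2=1$.

Take $\chi(t)=L+y(1-\max(t,q))$. Then $G(q)=G(1)=0$, $g(q)<0$ and $G'(1)<0$. The derivative $G'$ has the sign of the concave function $\chi-1/\sqrt{\xi''}$. Its signs on $[q,1]$ must therefore be $-,+,-$, and it is negative below $q$. Hence $q$ is the only minimizer of $g$, and $\chi$ solves (\ref{phi}). Equations (\ref{atq}) and (\ref{split}) give (\ref{cggsol}). The same argument shows, conversely, that a minimizer with $\Sigma>0$ and $KL^2<1$ has this form.

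To check (a), consider the convex function $\Theta(s)=\xi''(s)^{-1/2}-y(1-s)$. The equation for $L_t$ reads
\beq
\int_t^1\frac{ds}{[\Theta(s)+y(1-s)]^2}=\int_t^1\frac{ds}{[L_t+y(1-s)]^2}.
\label{mean}
\eeq
The band $t$ is stable exactly when the left side exceeds the right side evaluated with $\Theta(1)$ in place of $L_t$. The difference of the two integrands has the sign of $\Theta(1)-\Theta(s)$. By convexity, it is positive on an interval ending at $1$ and nonpositive before it. Stability at $q$ thus implies stability on $[q,1)$. It also implies $\Theta'(1)\ge0$, that is, $y\ge n/(2\sqrt K)$.

To check (b), let $t<q$ and $d=y\rho$. We have $\Theta(q)\ge L$, while $\Theta<L$ somewhere in $(q,1)$. So $\Theta$ decreases on $(0,q]$. Splitting (\ref{mean}) at $q$ gives $L\le L_t\le\Theta(t)$, and in particular $c(L_t+d)^2\le1$.

The constant profile $A$ gives
\[
U(t)\le\bar U(t)=\tfrac y2\big[A\xi'(t)+t/A\big]+\psi(t),\qquad\bar U(q)=\phi .
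\]
It suffices to prove $\bar U'\ge0$. Let $l=(R-ya)/(b+K)$ at the maximizer $R$ of (\ref{psi}), and put $A_l=l+d$ and $\zeta=blA_l$. From $v'=-c\rho$, $a'=-c$ and $b'=(b-c)/\rho$ we find
\beq
2\rho\,\bar U'=D+c\Big(dA-A_l^2+\frac1b\Big)=D\,(1-cAA_l)+c\,l\,(1-\zeta)\Big(\frac{A_l}\zeta-A\Big),
\label{Uprime}
\eeq
where $D=d/A-1+bl^2$. In a stable band $l=L_t$. In an unstable band $R=2\sqrt K\le1/L_t+KL_t$ and $\partial_R\psi\le0$, so $K^{-1/2}\le l\le L_t$. In both cases $\zeta\le1$, $A\le A_l$ and $cAA_l\le1$. Only the sign of $D$ remains.

In a stable band $D=d/A-d/A_l\ge0$. In an unstable band, rescale $H$ so that $K=1$, and put $m=1/b$. Instability gives $m\ge1+d$, while (\ref{jensen}) and $y\ge n/2$ give $m\le1+2d$. Also $A\le1+d$ and $l=(2m-d)/(m+1)$. So $D\ge0$ follows from
\[
\sqrt{1+d}\,(2m-d)-\sqrt m\,(m+1)\ge0 .
\]
The left side is concave for $m\ge1$ and vanishes at $m=1+d$. It is positive at $m=1+2d$, because $(2+3d)^2>4(1+d)(1+2d)$. This proves (b), and $y$ is regular.

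The main result is not limited to this one-step form. Take $\xi(t)=t^2+t^P$ and $y=2$, so that (\ref{suff}) holds. Every capped profile obeys $L\le\chi\le L+y(1-t)$, whence $\phi/y\ge\frac14\ln P$. The profile $1/P+4(1-t)$ gives $E_0(1)\le\frac18\ln P+O(1)$. So $\Sigma>0$ for large $P$. Suppose $\mu$ were a single atom. An atom at $t>0$ would require $t\xi''(t)\le\xi'(t)$, and an atom at $0$ would require $2(L+2)^2\le1$. Both are false, so here the counted states themselves break replica symmetry.

In the range (\ref{suff}), the annealed counterpart of (\ref{main}) for the model (\ref{model}) is (\ref{B}) with $v=\xi(1)$, $a=\xi'(1)$ and $\rho=1$ \cite{AB,Fyo}. This is the minimum in (\ref{phi}) restricted to straight profiles of slope $-y$. By strict convexity, it exceeds $\phi$ whenever $\mu\ne\delta_0$. That is the case in the example above, and for every $h>0$.

We turn to positive temperature. The Thouless--Anderson--Palmer (TAP) free energy \cite{TAP,CS,CGG} of a magnetization $x$ with self-overlap $\bar q=|x|^2$ is
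\beq
f_{\rm TAP}(x)=-H(x)-V(\bar q),\qquad V(\bar q)=\frac1{2\beta}\ln(1-\bar q)+\frac\beta2\,\xi_{\bar q}(1-\bar q).
\eeq
By rescaling, everything above applies on the sphere $|x|^2=\bar q$, with $\cQ_{\bar q}$ in place of $\cQ_1$. Let $\phi_{\bar q}$ be the resulting function, and put $\Psi(\bar q)=\phi_{\bar q}(y)+yV(\bar q)$.

\emph{Let $y$ be regular for every $\bar q$ in a compact interval $\mathcal J\subset(0,1)$. Suppose that $\Psi$ has a unique maximizer $q_1$ on $\mathcal J$, that $q_1$ is interior, and that $\Sigma>0$ there. Then the local minima of $f_{\rm TAP}$ with self-overlap in $\mathcal J$ have complexity $\Sigma$ at $f=-E-V(q_1)$, where $\Sigma$ and $E$ are evaluated at $q_1$.}

For the upper bound, repeat the conditional Kac--Rice estimate in the shell $\bar q\in\mathcal J$. The radial component of the gradient has density $O(\sqrt N/\theta)$, and $V$ adds to the Hessian a multiple of the identity and a bounded matrix of rank one. The sum of $e^{-yNf_{\rm TAP}}$ over the minima is thus bounded by the supremum over $\bar q$ and $R$ of $e^{N[yV+o_\eps(1)]}Z$. The proof of (\ref{soft}) is unchanged if $\bar q$ depends on $\eps$ and converges. With equicontinuity, this makes the bound uniform on $\mathcal J$. So the sum is at most $e^{N\Psi(q_1)+o(N)}$.

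For the lower bound, dilate the traps of the sphere $q_1$ over $|\bar q-q_1|\le\delta'$. Choose $\delta'$ small compared with the barrier $c_2$, and independent of $\eta$. On each of the spheres $q_1\pm\delta'$, the maximum of $H$ over a trap is then a state. Since $\Psi(q_1\pm\delta')<\Psi(q_1)$, the bound (\ref{upper}) shows that for small $\eta$ almost all these states have $f_{\rm TAP}\ge f+c_3$, with $c_3>0$ independent of $\eta$. So almost every dilated trap contains a local minimum with $f_{\rm TAP}\le f+C\eta$. By the upper bound, almost all of these minima also have $f_{\rm TAP}\ge f-C\eta$. This proves the statement.

Finally, let $1/\sqrt{\xi''}$ be convex again. The equations of \cite{CGG} are (\ref{cgg}) on the sphere $q_1$, together with $L=\beta(1-q_1)$. Their parameters $(s_1,s_0,t_1,\omega)$ are our $(q_1,q,L,y)$. We check that \emph{the hypotheses above hold on a small interval $\mathcal J$ around $q_1$, for every solution with $\Sigma>0$, $\xi''(q_1)L^2<1$ and $y<\beta$.}

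The minimizer depends continuously on $\bar q$. So the first two inequalities persist near $q_1$, and with them regularity. The envelope theorem gives
\[
\Psi'(\bar q)=\tfrac y2\big[r(L(\bar q))-r(\beta(1-\bar q))\big],\qquad r(l)=1/l+\xi''(\bar q)\,l ,
\]
and $r$ is strictly decreasing near $L$.

Take the minimizers for two nearby values $\bar q'<\bar q$. Use each as a trial profile for the other problem, extending it with slope $-y$ where needed. This shows that $\int_{\bar q'}^{\bar q}(\xi''\chi+1/\chi)$ is no larger for the minimizer at $\bar q$ than for the other one. The two profiles are parallel lines on this interval, so $L(\bar q)+y\bar q$ is nondecreasing. For $y<\beta$, the difference $L(\bar q)-\beta(1-\bar q)$ is then strictly increasing. Hence $\Psi'$ changes sign from positive to negative at $q_1$, as required.

\section{Conclusions}\label{sec:concl}

We have proved that, at every regular $y$, the quenched complexity of a spherical spin glass in a field is given by the convex problem (\ref{phi}). For the $p$-spin model this establishes the zero temperature result of \cite{CGG} on the whole interval between the ground state and the threshold. For general mixtures it establishes the supersymmetric formula of \cite{KDK} on an explicit domain, with no restriction on the level of RSB.

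The proof also accounts for the Legendre structure noted in \cite{Mon,CGG,ACGP}. By (\ref{split}), the full complexity is already found around one ground state of an inner sphere, and within that band the annealed count is exact. This is the picture proposed for Ising spins in \cite{Bou}. The earlier rigorous results \cite{Sub17,SZ,BSZ,BS} compare the first two moments of the count. Here the identity (\ref{square}) takes the place of the second moment, and it yields exactly the optimality condition of (\ref{phi}).

Several questions remain open. We do not know whether, for general mixtures, regularity can be weakened to $KL^2<1$. We have not counted saddles, nor minima beyond the threshold, where solutions without supersymmetry are expected to matter \cite{Ros,KDK}. At positive temperature our count is restricted to a window of self-overlaps, and we have not excluded a larger contribution from outside it. Finally, nothing here concerns the dynamics, and the identification of the threshold with the asymptotic dynamical energy in \cite{CGG} is left as a prediction.

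\end{document}
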